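\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\g{{\mathfrak g}}
\def\m{{\mathfrak m}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{{\rm Re}\,}

\begin{document}

\title{\Large Integrable geodesic flows on the suspensions\\
of groups of toric automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

This paper is devoted to integrable geodesic flows on torus bundles with linear monodromy. We begin with bundles over the circle and then pass to bundles over locally symmetric spaces.

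The suspension $M_A$ of $A\in GL(n,\Z)$ is obtained from $T^n\times\R$ by identifying $(w,z)$ with $(Aw,z+1)$. Consider on it the metrics
\begin{equation}\label{metric1}
ds^2=dz^2+dw^\top Q(z)\,dw,\qquad A^\top Q(z+1)A=Q(z),
\end{equation}
where $Q(z)$ is a positive definite matrix, real-analytic in $z$.

\begin{theorem}
For every $A\in GL(n,\Z)$ metrics of the form (\ref{metric1}) exist, and for each of them

1) the geodesic flow is Liouville integrable by $C^\infty$ first integrals;

2) every absolutely continuous invariant measure has zero entropy;

3) the topological entropy of the flow is
$$
h_{\rm top}=\sum_{|\lambda|>1}\log|\lambda|,
$$
where $\lambda$ runs over the eigenvalues of $A$, counted with multiplicities.
\end{theorem}

The first nontrivial examples, both with $n=2$, are due to Butler \cite{Bu1} for unipotent $A$ and to Bolsinov and Taimanov \cite{BT1} for hyperbolic $A$. The main theorem of \cite{BT2} gives a metric satisfying 1), 2) and the inequality $h_{\rm top}\ge\log\max|\lambda|$, provided that the spectrum of $A$ is real or $n=2$. Theorem 1 removes this assumption and replaces the inequality by the exact value. Systems with a potential on $M_A$ were treated by Liu and Zhang \cite{LZ}, with a correction by Matveev \cite{Mat}. We have not been able to check their assumptions on $A$, and statement 1) may overlap with their work. Our principal results are Theorems 2 and 3.

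Butler \cite{Bu2} used Toda lattices to obtain integrable systems on certain torus bundles over tori. As far as we know, all closed manifolds on which integrable geodesic flows have been found so far have almost polycyclic fundamental groups. In dimension three this is necessary if the singular set is tame \cite{Bu3}, and the flows on quotients of $SL(2,\R)$ studied in \cite{BVY} are integrable only on a part of the phase space. We show that the monodromy group $\Z$ can nevertheless be replaced by a lattice in an orthogonal or unitary group of any signature.

Let $\F=\R$ or $\C$, let $r,s,k\ge1$, and put $d=r+s$ and $S=\diag(1_r,-1_s)$. Let $G=O(r,s)$ or $U(r,s)$ be the group of the form $\la u,v\ra=u^*Sv$ on $\F^d$. Its symmetric space is
$$
X=\{J=\gamma S\gamma^{-1}:\ \gamma\in G\}.
$$
Take a torsion-free cocompact discrete subgroup $\Gamma\subset G$ and let it act on
$$
W=\Mat_{d\times k}(\F)\oplus W_0
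$$
by left multiplication on the first summand and orthogonally on a Euclidean space $W_0$, possibly zero. Suppose that $\Gamma$ preserves a lattice $\Lambda\subset W$. Such data exist for all $\F,r,s,k$ (see Section 7). The suspension
$$
M_\Gamma=\Gamma\backslash(X\times W/\Lambda)
$$
is a closed manifold with the locally homogeneous real-analytic metric
\begin{equation}\label{metric2}
ds^2=-\tfrac12\Tr(dJ)^2+\Tr(dw^*SJ\,dw)+|dw_0|^2 .
\end{equation}

\begin{theorem}
The geodesic flow of the metric (\ref{metric2}) on $M_\Gamma$ is Liouville integrable by $C^\infty$ first integrals if and only if $k\ge d-1$. Moreover,

1) for $k\ge d-1$ every absolutely continuous invariant measure has zero entropy;

2) for $k\le d-2$ the Liouville measure has positive entropy.
\end{theorem}

The base $\Gamma\backslash X$ lies in $M_\Gamma$ as the totally geodesic zero section. Hence the geodesic flows of certain closed real and complex hyperbolic manifolds of all dimensions, and of spaces of higher rank, are subsystems of integrable geodesic flows.

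For $G=O(1,1)$ and $W=\R^2$ one recovers the SOL-manifold of \cite{BT1}. Its complex analogue, $G=U(1,1)$ and $W=\C^2$, leads to the following statement.

\begin{theorem}
For every $g\ge2$ there is a closed orientable six-manifold $M_g$, fibred by four-tori over the surface of genus $g$, such that

1) $M_g$ carries a real-analytic metric whose geodesic flow is Liouville integrable by $C^\infty$ first integrals;

2) the Betti numbers of $M_g$ are
$$
b_1=b_5=2g,\qquad b_2=b_4=8g-4,\qquad b_3=12g-6.
$$
\end{theorem}

Taimanov \cite{T} proved that a closed manifold $M^n$ with an analytically integrable geodesic flow has an almost commutative fundamental group and $b_1\le n$. Conjecture 1 of \cite{BT2} asserts that $C^\infty$ integrability still implies
\begin{equation}\label{betti}
b_j(M^n)\le\binom nj\quad\mbox{for all }j.
\end{equation}
By the K\"unneth formula, $b_j(M_g\times T^{n-6})\ge2g$ for $0<j<n$. This gives

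\begin{corollary}
The conjecture (\ref{betti}) is false for every $n\ge6$ and every $0<j<n$. For these $n$ and $j$, the number $b_j$ is unbounded on the class of closed $n$-manifolds with $C^\infty$ integrable geodesic flows.
\end{corollary}

Since $\pi_1(M_g)$ maps onto a free group of rank $g$, we also obtain

\begin{corollary}
Every finitely generated group is a quotient of the fundamental group of a closed six-manifold with a $C^\infty$ integrable geodesic flow.
\end{corollary}

We do not settle (\ref{betti}) in dimensions $2\le n\le5$.

\section{Integrability and entropy}

Here we fix the terminology and state the known facts which will be used.

A) {\sl Integrability.} Let $M$ be a closed Riemannian manifold, $H$ the Hamiltonian of its geodesic flow, and $SM=\{H=1/2\}\subset T^*M$. The flow is called {\it integrable} if there are $\dim M$ smooth functions in involution on a neighborhood of $SM$, one of them being $H$, whose differentials are independent at almost every point of $SM$. This agrees with the definition in \cite{BT2}. The integrals constructed below are smooth on the whole of $T^*M$.

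B) {\sl Measure entropy.} The entropy of an invariant probability measure is at most the integral of the sum of the positive Lyapunov exponents (the Margulis--Ruelle inequality). For the Liouville measure equality holds (the Pesin formula), and the sum of all exponents is zero; see \cite{Mane}.

Suppose the flow is integrable. By Sard's theorem the critical values of the integrals on $SM$ form a null set. Its preimage is also null, because the integrals define a submersion almost everywhere. So almost every point lies on a Liouville torus, where all exponents vanish. Thus, as noted in \cite{BT2}, {\it an integrable flow has zero entropy for every absolutely continuous invariant measure}.

C) {\sl Topological entropy.} By the variational principle, the topological entropy of a flow on a compact metric space is the supremum of the entropies of its ergodic measures. By Abramov's formula \cite{Ab}, the entropy of a special flow is that of the base map divided by the mean return time.

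We need two results from \cite{Bowen}. First, an automorphism $A$ of a torus has $h_{\rm top}(A)=\sum_{|\lambda|>1}\log|\lambda|$. Second, if $f$ and $f'$ are continuous maps of compact metric spaces and $\pi f=f'\pi$ for a continuous surjection $\pi$, then
\begin{equation}\label{bowen}
h_{\rm top}(f)\le h_{\rm top}(f')+\sup_y h(f,\pi^{-1}(y)).
\end{equation}
Here $h(f,C)$ is the limit, as $\varepsilon\to0$, of the exponential growth rate in $T$ of the least cardinality of a $(T,\varepsilon)$-spanning set for $C$.

\section{The construction of the first integrals}

Both (\ref{metric1}) and (\ref{metric2}) belong to the following scheme. A group $\Gamma$ acts freely, properly discontinuously and cocompactly by isometries on a connected analytic Riemannian manifold $X$ of dimension $m$. It also acts linearly on a vector space $W$, preserving a lattice $\Lambda$. We are given Euclidean norms $|w|_x$ on $W$, analytic in $x\in X$, with $|\gamma w|_{\gamma x}=|w|_x$. Then $ds_X^2+|dw|_x^2$ is a metric on $M=\Gamma\backslash(X\times W/\Lambda)$. On the covering $X\times W/\Lambda$ its Hamiltonian is
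$$
H=\tfrac12\left(|\xi|^2+|p|_x^2\right),\qquad \xi\in T_x^*X,\quad p\in W^*.
$$
The momentum $p$ is conserved, and $x$ moves in the potential $\frac12|p|_x^2$. Since $p$ does not descend to $T^*M$, we must replace it by $\Gamma$-invariant functions.

Call a countable group $\Delta\subset GL(n,\R)$ {\it escaping} if there is an open set $U\subset\R^n$ of full measure with the following property: for any compact sets $C\subset U$ and $C'\subset\R^n$, only finitely many $\gamma\in\Delta$ satisfy $\gamma C\cap C'\ne\emptyset$.

The next lemma takes the place of the explicit flat functions of \cite{Bu1,BT1,BT2}. The idea of assembling integrals from pieces supported in disjoint balls was used by Bolsinov and Jovanovi\'c \cite{BJ}.

\begin{lemma}\label{inv}
If $\Delta$ is escaping, then there is a $C^\infty$ map $\Phi:\R^n\to\R^n$ such that $\Phi\circ\gamma=\Phi$ for all $\gamma\in\Delta$ and $\det d\Phi\ne0$ almost everywhere.
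\end{lemma}

{\sl Proof.} An element $\gamma\ne1$ fixes only a proper subspace, so the set $U'$ of points of $U$ with trivial stabilizer has full measure. By the escaping property, each point of $U'$ is the center of an open ball $B$ with $\overline B\subset U$ and $\gamma B\cap B=\emptyset$ for all $\gamma\ne1$. Cover $U'$ by a sequence $B_1,B_2,\dots$ of such balls. The translates of $\overline B_j$ form a locally finite family in $\R^n$, so $\Delta\overline B_j$ is closed. Therefore
$$
O=\bigcup_j\Big(B_j\setminus\bigcup_{l<j}\Delta\overline B_l\Big)
$$
is open. Its translates are pairwise disjoint, and they cover $U'$ outside the null set $\bigcup_j\Delta\,\partial B_j$.

By Vitali's theorem, $O$ is, up to a null set, a disjoint union of open balls $D_j=\{|p-c_j|<r_j\}$ with closures in $O$. Put
$$
\varphi_j(p)=\exp\Big(-\frac1{r_j^2-|p-c_j|^2}\Big)\,(p-c_j)
$$
in $D_j$, and $\varphi_j=0$ elsewhere. The Jacobian of $\varphi_j$ is analytic in $D_j$ and nonzero at $c_j$, hence nonzero almost everywhere in $D_j$.

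The sum $\Phi_j=\sum_{\gamma}\varphi_j\circ\gamma$ is locally finite on all of $\R^n$, so it is smooth and invariant. Choose $\varepsilon_j>0$ such that the $C^j$-norm of $\varepsilon_j\Phi_j$ on $\{|p|\le j\}$ is at most $2^{-j}$. Then $\Phi=\sum_j\varepsilon_j\Phi_j$ is smooth and invariant, and it equals $\varepsilon_j\varphi_j\circ\gamma$ on $\gamma^{-1}D_j$. These sets fill $\R^n$ up to a null set. The lemma is proved.

\begin{proposition}\label{crit}
Suppose that

a) the image of $\Gamma$ in $GL(W^*)$ is escaping;

b) there are $\Gamma$-invariant analytic functions $F_1,\dots,F_m$ on $T^*X\times W^*$ which for each fixed $p$ commute on $T^*X$ with one another and with $H$, and which for at least one $p$ are independent at some point of $T^*X$.

Then the geodesic flow on $M$ is integrable.
\end{proposition}

{\sl Proof.} Fix $p$ as at the end of b). By analyticity there is a point of $T^*X$ where the $dF_j$ are independent and $dH\ne0$. The $dF_j$ span a Lagrangian subspace, which must contain $dH$. So one of the $F_j$ can be exchanged for $H$, and we may assume that $F_m=H$. Again by analyticity, the differentials of the $F_j$ along $T^*X$ are independent almost everywhere in $T^*X\times W^*$.

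Add to the $F_j$ the components of the map $\Phi(p)$ from Lemma \ref{inv}. We get $\dim M$ smooth functions which descend to $T^*M$. None of them depends on $w$, so their brackets are computed on $T^*X$ with $p$ fixed, and vanish. Their Jacobi matrix is block triangular, so they are independent almost everywhere in $T^*M$.

By Fubini's theorem they are independent at almost every point of some level $\{H=c\}$ with $c>0$. A dilation of the momenta takes this level to $SM$ and multiplies $H$ and the Poisson bracket by constants. Composing our functions with it, we obtain the proposition.

\section{Proof of Theorem 1}

A) {\sl The metric.} The series
$$
Q(z)=\sum_{j\in\Z}e^{-(z+j)^2}(A^j)^\top A^j
$$
converges locally uniformly for $z\in\C$. It is positive definite for real $z$ and satisfies $A^\top Q(z+1)A=Q(z)$. From now on $Q$ is any matrix as in (\ref{metric1}).

B) {\sl Integrability.} Here $X=\R$, and condition b) of Proposition \ref{crit} holds with $F_1=H$. The momenta are transformed by $B=(A^\top)^{-1}$. We check that the group generated by $B$ is escaping. This is trivial if it is finite, so let $B$ have infinite order.

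Suppose that $B$ has an eigenvalue off the unit circle. Since $|\det B|=1$, there are eigenvalues with $|\lambda_+|>1>|\lambda_-|$, and nonzero complex-valued linear forms $\ell_\pm$ with $\ell_\pm(Bp)=\lambda_\pm\ell_\pm(p)$. Put $U=\{\ell_+\ell_-\ne0\}$. Then $|\ell_\pm(B^jp)|\to\infty$ as $j\to\pm\infty$, uniformly on compact subsets of $U$.

Otherwise all eigenvalues are roots of unity, by Kronecker's theorem. Hence $B^q=1+N$ for some $q\ge1$ and some nilpotent $N\ne0$. Let $N^e\ne0=N^{e+1}$ and put $U=\{N^ep\ne0\}$. For $j\in\Z$ and $0\le l<q$ we have
$$
N^{e-1}B^{qj+l}p=B^l(N^{e-1}p+jN^ep).
$$
This tends to infinity as $|j|\to\infty$, uniformly on compact subsets of $U$.

Statement 1) follows, and statement 2) follows from Section 2B.

C) {\sl The topological entropy.} Let $f$ be the time-one map of the flow, and let $\xi=\dot z$ be the momentum conjugate to $z$. On the torus $\{z=0,\ p=0,\ \xi=-1\}$ the map $f$ acts as $A$. Hence $h_{\rm top}(f)\ge h_{\rm top}(A)$, as in \cite{BT2}.

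For the opposite inequality we apply (\ref{bowen}) to the map which forgets $w$. It sends $SM_A$ onto the compact space
$$
Y=\{(z,\xi,p):\ \xi^2+|p|_z^2=1\}\,/\,(z,\xi,p)\sim(z+1,\xi,Bp).
$$

Consider two points of one fibre. Their lifted trajectories have the same $z(t)$, $\xi(t)$ and $p$, and the difference $\delta$ of their $w$-coordinates is constant. Their distance in $SM_A$ at time $t$ is at most $C\,{\rm dist}_{T^n}(A^{-j}\delta,0)$, where $j=\lfloor z(t)\rfloor$ and $C$ is a constant. Since $|\dot z|\le1$, for $0\le t\le T$ with $T$ an integer the values of $j$ lie in a set $\{b-T,\dots,b\}$. So if $E$ is a $(T+1,\varepsilon)$-spanning set for $A$, then $A^bE$ is a $(T+1,C\varepsilon)$-spanning set for the fibre. The last term of (\ref{bowen}) is therefore at most $h_{\rm top}(A)$.

It remains to show that each ergodic measure $\nu$ of the flow on $Y$ has zero entropy. There are three kinds of trajectories.

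1) The function $\xi(t)$ has at least two zeros. By reversibility $z(t)$ is symmetric about both of them, so the trajectory is periodic or stationary. If $\nu$ is carried by such trajectories, its entropy is zero.

2) The function $\xi(t)$ has exactly one zero. The set of points for which this zero lies in $[0,1)$ has pairwise disjoint images under the iterates of the time-one map. So these trajectories form a $\nu$-null set.

3) The function $\xi(t)$ has no zeros. If $\nu$ is carried by such trajectories, then $\xi$ has the same sign almost everywhere. By Birkhoff's theorem, $z(t)$ then runs over the whole line for almost every trajectory. Hence $|B^{-j}p|_0=|p|_j\le1$ for all $j\in\Z$. The flow is a special flow over the section $z\in\Z$, with return time at least $1$ and return map $p\mapsto B^{\mp1}p$. This map acts on the compact set $\{\sup_j|B^jp|_0\le1\}$ as an isometry of the norm $\sup_j|B^jp|_0$. So it has zero entropy, and so does $\nu$ by Abramov's formula.

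Theorem 1 is proved.

\section{Proof of Theorem 2 for $k\ge d-1$}

A) {\sl The Hamiltonian.} This paragraph applies to all $k$. For $J=\gamma S\gamma^{-1}$ we have $J^2=1$ and $SJ=(\gamma^{-1})^*\gamma^{-1}$. Thus $|u|_J^2=\la u,Ju\ra$ is a positive definite form on $\F^d$. It is preserved by $J$, and so
\begin{equation}\label{cs}
|\la u,v\ra|\le|u|_J|v|_J .
\end{equation}

Equip $gl(d,\F)$ with the form $(Y,Z)=\Re\Tr YZ$. Then $gl(d,\F)=\g\oplus\m$, where $\g$ and $\m$ consist of the skew-adjoint and the self-adjoint operators with respect to $\la\cdot,\cdot\ra$. This sum is orthogonal, $\g$ is the Lie algebra of $G$, and
$$
[\g,\m]\subset\m,\qquad[\m,\m]\subset\g,\qquad X\subset\m .
$$

To $\xi\in T_J^*X$ assign the element $\Omega\in\g$ defined by $(\Omega,Y)=\xi([Y,J])$ for $Y\in\g$. This identifies $T^*_JX$ with the orthogonal complement of the centralizer of $J$ in $\g$, which is $\{\Omega\in\g:\Omega J=-J\Omega\}$. Such an $\Omega$ is self-adjoint for $|\cdot|_J$, so its operator norm is at most $(\Tr\Omega^2)^{1/2}$. Since $\Omega$ is the momentum map of the $G$-action, for $Y,Y'\in\g$ and $Z,Z'\in\m$ we have
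\begin{equation}\label{br}
\begin{gathered}
\{(\Omega,Y'),(\Omega,Y)\}=(\Omega,[Y',Y]),\qquad
\{(J,Z),(\Omega,Y)\}=(J,[Z,Y]),\\
\{(J,Z),(J,Z')\}=0 .
\end{gathered}
\end{equation}
If $Y\in\g$ anticommutes with $J$, the vector $[Y,J]$ has squared length $2\Tr Y^2$ in the metric (\ref{metric2}). Hence $|\xi|^2=\frac12\Tr\Omega^2$.

Identify $W^*$ with $W$ by the $\Gamma$-invariant pairing $\Re\Tr(p^*Sw)+q\cdot w_0$, where $p\in\Mat_{d\times k}(\F)$ and $q\in W_0$. Then
\begin{equation}\label{ham}
H=\tfrac14\Tr\Omega^2+\tfrac12\Tr PJ+\tfrac12|q|^2,\qquad P=pp^*S\in\m .
\end{equation}
Note that $\Tr PJ=\sum_j|p_j|_J^2$, where the $p_j$ are the columns of $p$.

B) {\sl The monodromy.}

\begin{lemma}\label{esc}
If $k\ge d-1$, then $\Gamma$ is escaping on $W^*$.
\end{lemma}

{\sl Proof.} Let $U$ be the open set of pairs $(p,q)$ such that $pp^*+tS$ is positive definite for some $t\in\R$. If $k\ge d$, almost every $p$ has rank $d$, and we may take $t=0$. If $k=d-1$, then for almost every $p$ the kernel of $pp^*$ is spanned by one vector $u$ with $u^*Su\ne0$, and we may take a small $t$ of the same sign as $u^*Su$. So $U$ has full measure.

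Near any point of $U$ we have $pp^*+tS\ge c\cdot1$ with fixed $t$ and $c>0$. Since $\gamma S\gamma^*=S$ for $\gamma\in G$,
$$
\Tr(\gamma p)(\gamma p)^*+t(r-s)=\Tr\gamma(pp^*+tS)\gamma^*\ge c\Tr\gamma\gamma^* .
$$
Every bounded set of matrices contains only finitely many elements of $\Gamma$. The lemma is proved.

C) {\sl The integrals on $T^*X$.} The system (\ref{ham}) is a noncompact version of the Neumann system on a Grassmannian. We use the Lax matrix
$$
L(\lambda)=P+\lambda\Omega+\lambda^2J .
$$
Matrices of this type and the involutivity of their invariants go back to Moser \cite{Moser} and to Reyman and Semenov-Tian-Shansky \cite{RS}; see \cite{FJ} for the compact case. We give direct proofs of what is needed.

Let ${\cal A}$ be the real algebra generated by the real and imaginary parts of the coefficients of the polynomials $\Tr L(\lambda)^j$, $j\ge0$. The group $\Gamma$ conjugates $P$, $\Omega$ and $J$ simultaneously, so ${\cal A}$ consists of $\Gamma$-invariant analytic functions on $T^*X\times W^*$. It contains $\Re\det(L(\lambda)-\mu)$ for all $\lambda,\mu\in\C$. It also contains $4H-2|q|^2$, which is the coefficient of $\lambda^2$ in $\Tr L(\lambda)^2$.

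\begin{lemma}\label{comm}
For each fixed $p$ the functions from ${\cal A}$ commute on $T^*X$.
\end{lemma}

{\sl Proof.} It suffices to consider $f=\Re(c\Tr L(\lambda)^j)$ and $f'=\Re(c'\Tr L(\mu)^l)$ with $c,c'\in\F$ and real $\lambda,\mu$ such that $\lambda^2\ne\mu^2$. Put $U=cjL(\lambda)^{j-1}$ and $V=c'lL(\mu)^{l-1}$. Write $U=U_0+U_1$ and $V=V_0+V_1$ according to $\g\oplus\m$, and let
$$
\alpha_0=(\Omega,[U_0,V_0]),\qquad\alpha_1=(\Omega,[U_1,V_1]),
$$
$$
\beta=(J,[U_1,V_0]),\qquad\beta'=(J,[U_0,V_1]).
$$
We have $df=\lambda(U_0,d\Omega)+\lambda^2(U_1,dJ)$, and similarly for $f'$. By (\ref{br}),
$$
\{f,f'\}=\lambda\mu\,(\alpha_0+\lambda\beta+\mu\beta').
$$
Pair the identity $[L(\lambda),U]=0$ with $V_0$ and $V_1$, and the identity $[L(\mu),V]=0$ with $U_1$ and $U_0$:
\begin{align*}
\lambda\alpha_0+(P,[U_1,V_0])+\lambda^2\beta&=0,&
\lambda\alpha_1+(P,[U_0,V_1])+\lambda^2\beta'&=0,\\
\mu\alpha_1+(P,[U_1,V_0])+\mu^2\beta&=0,&
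\mu\alpha_0+(P,[U_0,V_1])+\mu^2\beta'&=0 .
\end{align*}
Subtract the lower equations from the upper ones, multiply the two differences by $\lambda$ and $\mu$ respectively, and add. The result is
$$
(\lambda^2-\mu^2)(\alpha_0+\lambda\beta+\mu\beta')=0,
$$
which proves the lemma.

\begin{lemma}\label{indep}
If $k\ge d-1$, then for some $p$ the algebra ${\cal A}$ contains $\dim X$ functions which are independent at some point of $T^*X$.
\end{lemma}

{\sl Proof.} Put $a_j=r-j$ for $j=1,\dots,d$. The matrix $\diag(|a_1|,\dots,|a_d|)$ has rank $d-1\le k$, so it equals $pp^*$ for some $p$. Then $P=\diag(a_1,\dots,a_d)$.

Near the point $J=S$, $\Omega=0$ take as coordinates the upper right $r\times s$ blocks $x$ of $J$ and $y$ of $\Omega$. Let $O_j$ denote terms of order at least $j$ in $x,y$. The equations $J^2=1$ and $\Omega J=-J\Omega$ give
$$
J=\begin{pmatrix}1+O_2&x\\-x^*&-1+O_2\end{pmatrix},\qquad
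\Omega=\begin{pmatrix}O_2&y\\y^*&O_2\end{pmatrix}.
$$
For each pair $j\le r<l$ put
$$
\omega_{jl}=\sqrt{\frac{a_j-a_l}2},\qquad
F^\pm_{jl}=\Re\det\Big(L(\pm i\omega_{jl})-\frac{a_j+a_l}2\Big).
$$
The numbers $a_j$ in this formula are constants, so $F_{jl}^\pm\in{\cal A}$.

At $x=y=0$ the matrix under the determinant is diagonal. Its entries are $a_e-a_j$ for $e\le r$ and $a_e-a_l$ for $e>r$. Exactly the $j$-th and the $l$-th of them vanish. Let $C_{jl}\ne0$ be the product of the others. The $j$-th and $l$-th diagonal entries are $O_2$, and all off-diagonal entries are $O_1$. So the only term of the determinant of order less than three comes from the transposition of $j$ and $l$. For $\lambda=\pm i\omega_{jl}$ it equals, up to $O_3$,
$$
-C_{jl}\,(\lambda y_{jl}+\lambda^2x_{jl})(\lambda\bar y_{jl}-\lambda^2\bar x_{jl}).
$$
Therefore
$$
F_{jl}^\pm=C_{jl}\,\omega_{jl}^2\,|y_{jl}\pm i\omega_{jl}x_{jl}|^2+O_3 .
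$$

If $\F=\R$, then $\dim X=rs$, and the $rs$ forms $y_{jl}+i\omega_{jl}x_{jl}$ are complex coordinates on the space of pairs $(x,y)$. In this case take the functions $F_{jl}^+$. If $\F=\C$, then $\dim X=2rs$, and the $2rs$ forms $y_{jl}\pm i\omega_{jl}x_{jl}$ are complex coordinates. In this case take all the $F_{jl}^\pm$.

In both cases the quadratic parts of the chosen functions are independent. So the exterior product of their differentials has a nonzero lowest-order term. The lemma is proved.

\medskip

Lemmas \ref{esc}, \ref{comm} and \ref{indep} verify the assumptions of Proposition \ref{crit}. Thus the flow is integrable for $k\ge d-1$, and statement 1) follows from Section 2B.

\section{Proof of Theorem 2 for $k\le d-2$}

We shall find an open subset of $SM_\Gamma$ on which some Lyapunov exponent is negative. By Section 2B, the Liouville entropy is then positive and the flow is not integrable.

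Consider a trajectory on $X\times W/\Lambda$ for which the eigenvalues $c_1,\dots,c_k$ of the constant matrix $p^*Sp$ are nonzero. Multiplying $p$ on the right by an orthogonal or unitary matrix changes neither $P$ nor the motion of $(J,\Omega)$. So we may assume that $\la p_j,p_l\ra=c_j\delta_{jl}$. Let $N\subset\F^d$ be the orthogonal complement of the columns $p_j$ with respect to $\la\cdot,\cdot\ra$. We use two conservation laws.

First, $H$ commutes on $T^*X$ with $(\Omega,Z)$ for each $Z\in\g$ with $Zp=0$. These $Z$ are all the skew-adjoint operators of $N$, extended by zero. Hence the operator
$$
Y:N\to N,\qquad Yu=\Omega u-\sum_j\frac{\la p_j,\Omega u\ra}{c_j}\,p_j,
$$
is constant along the trajectory.

Second, let $\sigma_j$ be the sign of $c_j$. Since $|Jp_j-\sigma_jp_j|_J^2=2|p_j|_J^2-2|c_j|$, the number $\delta\ge0$ defined by
$$
\delta^2=\Tr\Omega^2+\sum_j|Jp_j-\sigma_jp_j|_J^2=4H-2|q|^2-2\sum_j|c_j|
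$$
is also constant.

Suppose that $Yu=\theta u$ with $0\ne u\in N$ and $\theta\in\F$. By (\ref{br}) and (\ref{ham}) we have $\dot J=\frac12[\Omega,J]=-J\Omega$. Consequently
$$
\frac d{dt}|u|_J^2=-\la u,J\Omega u\ra
=-\theta|u|_J^2-\sum_j\frac{\la u,Jp_j\ra\la p_j,\Omega u\ra}{c_j}.
$$
By (\ref{cs}),
$$
|\la u,Jp_j\ra|=|\la u,Jp_j-\sigma_jp_j\ra|\le\delta|u|_J,\qquad
|\la p_j,\Omega u\ra|\le\sqrt{2H}\,\delta|u|_J .
$$
Thus for all $t$
\begin{equation}\label{decay}
\frac d{dt}\log|u|_J^2\le-\kappa,\qquad
\kappa=\Re\theta-\delta^2\sqrt{2H}\,\sum_j|c_j|^{-1},
\end{equation}
and $\kappa$ does not depend on $t$.

Now take $J=S$ and $q=0$. Let the $p_j$ be distinct vectors of the standard basis other than the first and the last; this is possible because $k\le d-2$. Let $\Omega=\varepsilon(E_{1d}+E_{d1})$, where the $E_{jl}$ are matrix units. Then $\theta=\varepsilon$ is a simple eigenvalue of $Y$, and
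$$
\kappa=\varepsilon-2k\varepsilon^2\sqrt{k+\varepsilon^2}>0
$$
for small $\varepsilon>0$. A simple eigenvalue varies continuously, and stays real if $\F=\R$. So $\kappa>0$ for all nearby initial data. Since $\kappa$ is homogeneous of degree one in the momenta, it is positive on a nonempty open subset of $\{H=1/2\}$.

Finally, translations along $w=(u,0,\dots,0)\in W$ commute with the flow on the covering. They define a solution of the variational equation along our trajectory. As $SM_\Gamma$ is compact, its norm is comparable to $|u|_{J(t)}$. By (\ref{decay}) its Lyapunov exponent is at most $-\kappa/2<0$.

Theorem 2 is proved.

\section{The lattices and the proof of Theorem 3}

A) {\sl Lattices for arbitrary $\F,r,s,k$.} Let $R=\Z[\sqrt2]$ if $\F=\R$, and $R=\Z[\sqrt2,i]$ if $\F=\C$. The form
$$
|u_1|^2+\dots+|u_r|^2-\sqrt2\,\big(|u_{r+1}|^2+\dots+|u_d|^2\big)
$$
has signature $(r,s)$, so we may identify its group with $G$. The automorphism $\sigma$ of $R$ which changes the sign of $\sqrt2$ and fixes $i$ makes this form positive definite. By the compactness criterion of \cite{BHC,MT}, the matrices over $R$ which preserve such a form make up a cocompact discrete subgroup of $G$. By Selberg's lemma it has a torsion-free subgroup $\Gamma$ of finite index.

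Let $\gamma\in\Gamma$ act on $W_0=\Mat_{d\times k}(\F)$ as $\gamma^\sigma$. This action preserves a Euclidean structure, and
$$
\Lambda=\{(w,w^\sigma):\ w\in\Mat_{d\times k}(R)\}
$$
is a $\Gamma$-invariant lattice in $W$.

B) {\sl The manifolds $M_g$.} For $U(1,1)$ one can do without $W_0$. Let $D$ be the quaternion algebra over $\Q$ ramified exactly at $2$ and $13$. Then $D\otimes\R=\Mat_{2\times2}(\R)$. Denote this space by $W$, and let $\Lambda\subset D$ be a maximal order. It is a lattice in $W$.

The elements of $\Lambda$ of determinant one form a cocompact discrete subgroup $\Lambda^1\subset SL(2,\R)$. By Eichler's formula, the quotient of the hyperbolic plane by it has area $\frac\pi3(2-1)(13-1)=4\pi$; see \cite[Chapter IV]{V}.

An element of finite order other than $\pm1$ would generate a subfield $\Q(i)$ or $\Q(\sqrt{-3})$ of $D$. This is impossible, because $13$ splits in both fields. So $\Lambda^1/\{\pm1\}$ is the fundamental group of a closed orientable surface of genus two. Its Euler number is even, so it lifts to $SL(2,\R)$, and hence to $\Lambda^1$. Let $\Gamma$ be a subgroup of index $g-1$ in the lift. It uniformizes a surface $\Sigma$ of genus $g$, and it preserves $\Lambda$ when acting on $W$ by left multiplication.

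Identify a real matrix with columns $w_1,w_2$ with the vector $u=w_1+iw_2\in\C^2$. The determinant becomes the Hermitian form ${\rm Im}(\bar u_1u_2)$ of signature $(1,1)$, and $SL(2,\R)$ becomes the cocompact subgroup $SU(1,1)$ of $U(1,1)$. We are in the situation of Theorem 2 with $\F=\C$, $d=2$, $k=1$ and $W_0=0$. Hence the geodesic flow on $M_g=M_\Gamma$ is integrable.

Taking $W_0=\R^{n-6}$ with the trivial action gives the same conclusion for $M_g\times T^{n-6}$. The manifolds $M_g$ themselves are classical: they are Kuga fibre varieties \cite{Kuga}.

C) {\sl The Betti numbers.} The manifold $M_g$ is orientable because $\Gamma$ lies in a connected group. The Leray spectral sequence of $M_g\to\Sigma$ has
$$
E_2^{a,b}=H^a\big(\Sigma;{\textstyle\bigwedge^b}W^*\big).
$$
We apply Lieberman's trick. The map $w\mapsto2w$ acts on $E_2^{a,b}$ as multiplication by $2^b$ and commutes with the differentials. So they all vanish.

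Let $V=\R^2$ be the standard representation of $SL(2,\R)$. Then
$$
{\textstyle\bigwedge^1}W^*\cong{\textstyle\bigwedge^3}W^*\cong V\oplus V,\qquad
{\textstyle\bigwedge^2}W^*\cong\R^3\oplus{\rm Sym}^2V,
$$
with the trivial action on $\R^3$. The modules $V$ and ${\rm Sym}^2V$ are self-dual. They have no nonzero $\Gamma$-invariant vectors, since $\Gamma$ preserves no point, ideal point or geodesic of the hyperbolic plane. So for each of them $H^0=H^2=0$, and the Euler characteristic shows that $\dim H^1$ is $2g-2$ times the dimension of the module. Therefore
$$
b_1=2g,\qquad b_2=1+4(2g-2)+3,\qquad b_3=3\cdot2g+3(2g-2).
$$
Poincar\'e duality gives $b_4$ and $b_5$. Theorem 3 is proved.

\section{Remarks and open problems}

The integrability on $M_g$ can be seen without the Lax matrix. Here $X$ is the hyperbolic plane of curvature $-1$. A momentum $p\in\C^2$ with $\la p,p\ra\ne0$ is an eigenvector of a unique $J_p\in X$, and
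$$
|p|_J^2=|\la p,p\ra|\,\cosh{\rm dist}(J,J_p).
$$
So the point $J$ moves in an attracting central field, and the additional integral comes from the angular momentum about $J_p$. Almost every geodesic stays over a bounded disc in $X$. The hyperbolic geodesic flow of $\Sigma$ lies in the null set $p=0$.

By Taimanov's theorem \cite{T}, the integrals in Theorems 2 and 3 cannot be made real-analytic for any choice of the metric. The same holds in Theorem 1 when $A$ has infinite order. Liu, Liu and Zhang \cite{LLZ} have recently proved that analytic integrability forces zero topological entropy, which was Conjecture 2 of \cite{BT2}; see also \cite{CJ}.

The natural attempt to lower the dimension in Theorem 3 is to take $G=O(2,1)$ and $W=\R^3$. It gives five-manifolds with arbitrarily large $b_1$. But then $k=d-2$, and by Theorem 2 the flow of (\ref{metric2}) is not integrable. The following question is left open.

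\begin{problem}
Do the inequalities (\ref{betti}) hold for $C^\infty$ integrable geodesic flows in dimensions $2\le n\le5$?
\end{problem}

For $n=2$ this is the question, recorded as Problem 1 in \cite{BT2}, whether a surface of higher genus can carry such a flow.

All our examples are aspherical, and the construction depends on infinite monodromy. So we also ask

\begin{problem}
Do the inequalities (\ref{betti}) hold for simply connected manifolds with $C^\infty$ integrable geodesic flows?
\end{problem}

\end{document}
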